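\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}

\begin{document}
\title[Great circle fibrations of the seven--sphere]{Great Circle Fibrations
of the Seven--Sphere which cannot be Deformed to a Hopf Fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Gluck and Warner proved in 1983 that the space of oriented
great circle fibrations of $\Sp^{3}$ deformation retracts onto the Hopf
fibrations. This article shows that the corresponding statement for smooth
fibrations of higher spheres is false. Using a complex structure which varies
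from point to point but is constant along the flow, we give an explicit
real--analytic great circle fibration of $\Sp^{7}$ whose path component
contains no Hopf fibration. The obstruction is the exotic $8$--sphere:
attaching a ball to the disc bundle of the fibration produces a manifold which
is homeomorphic, but not diffeomorphic, to $\CP^{4}$.

\vspace{.2in}

{\bf Mathematics subject classification:} 53C12, \ 55R25, \ 57R55

\section{Introduction}

Let $V$ be a Euclidean space of dimension $2n+2$, with unit sphere
$\Sp^{2n+1}$. If $J$ is an orthogonal complex structure on $V$, the orbits of
the vector field $v\mapsto Jv$ are great circles, and form a Hopf fibration.
More generally, by a ``great circle flow'' we mean a smooth unit vector field
on $\Sp^{2n+1}$ all of whose orbits are great circles. This is the same thing
as a smooth fibration of the sphere by oriented great circles. The set of
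these flows will be written $\mathcal{F}(\Sp^{2n+1})$. It is given the $C^{r}$
topology, where any choice of $1\leq r\leq\infty$ may be made. The Hopf flows
form a subspace $\mathcal{H}(\Sp^{2n+1})\cong O(2n+2)/U(n+1)$ with two
components.

For $n=1$ the relation between the two spaces was determined by Gluck and
Warner [5]. They identified great circle fibrations with distance--decreasing
maps between $2$--spheres, the Hopf fibrations being the constant maps, and
deduced that $\mathcal{F}(\Sp^{3})$ deformation retracts onto
$\mathcal{H}(\Sp^{3})$.

Work in higher dimensions has been motivated largely by the Blaschke
conjecture. In a Blaschke manifold modelled on complex projective space, the
geodesics joining a point to its cut locus fibre the unit tangent sphere by
great circles, and the manifold is obtained by attaching a ball to the
corresponding disc bundle (cf. [1], [6]). Sato [16], Yang [19] and McKay [15]
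were thus led to study the equivalence of an individual great circle fibration
with a Hopf fibration under homeomorphisms or diffeomorphisms of the sphere.
The topology of the space of all such fibrations is a different matter. Cahn,
Gluck and Nuchi [2] point out that no generalisation of the Gluck--Warner
theorem to higher dimensions had been found. They prove an infinitesimal
version of it in every dimension, and show that every germ of a great circle
fibration extends to the whole sphere. The problem left open is the global one:

\vspace{.1in}

{\em Does $\mathcal{F}(\Sp^{2n+1})$ deformation retract onto
$\mathcal{H}(\Sp^{2n+1})$ for every $n$? In particular, can every great circle
fibration be deformed to a Hopf fibration?}

\vspace{.1in}

We answer both questions in the negative. Our construction resembles an idea of
Harris and Wysocki [9], developed by them for pseudoholomorphic curves near
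periodic Reeb orbits. When a flow preserves a complex structure, one may pass
to coordinates in which that structure is constant, and the remaining
information is carried by the diffeomorphism which identifies the coordinates
globally. In section 4 of [9] great circle flows on $\Sp^{3}$ are treated from
this point of view. They are written, up to sign, as $X(v)=J(v)v$, where
$J(v)$ is a linear complex structure which is constant along each orbit (the
osculating structure of McKay [14]).

On $\Sp^{7}$ there is much more room for such invariant structures. Write
$V=\Hq^{2}$, and let $\pi:\Sp^{7}\to\HP^{1}=\Sp^{4}$ send $v$ to the
quaternionic line $\Hq v$. Left multiplication by a point of the unit sphere
$\Sp^{2}\subset\operatorname{Im}\Hq$ is a complex structure preserving every
such line. We may therefore choose this point as an arbitrary smooth function
of the line. The resulting flow can always be straightened to a Hopf flow, by
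rotating each line separately. However, the straightening map may be an exotic
diffeomorphism of $\Sp^{7}$.

\vspace{.1in}

{\bf Theorem 1} (cf. section 4) {\em For every smooth map
$\phi:\Sp^{4}\to\Sp^{2}$, the vector field
\[X_{\phi}(v)=\phi(\pi(v))\,v\]
is a volume--preserving great circle flow on $\Sp^{7}$. It can be joined to a
Hopf flow by a path in $\mathcal{F}(\Sp^{7})$ if and only if $\phi$ is
null--homotopic. The space $\mathcal{F}(\Sp^{7})$ has at least four components,
and does not deformation retract onto $\mathcal{H}(\Sp^{7})$.}

\vspace{.1in}

Recall here that $\pi_{4}(\Sp^{2})=\Z/2$, so that essential maps $\phi$ exist.
To separate the components we use the closed manifold $C(X)$ formed by
attaching the unit ball of $V$ to the disc bundle of $X$. Let $\Sigma^{8}$
denote the exotic $8$--sphere.

\vspace{.1in}

{\bf Theorem 2} (cf. section 4) {\em If $\phi$ is essential, then
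$C(X_{\phi})$ is diffeomorphic to $\CP^{4}\#\Sigma^{8}$, and not to $\CP^{4}$.
There are diffeomorphisms of $\Sp^{7}$ carrying $X_{\phi}$ to a Hopf flow, but
none of them extends to a diffeomorphism of the ball.}

\vspace{.1in}

Theorem 2 is compatible with the statement that every great circle fibration
is smoothly equivalent to a Hopf fibration. It shows that the equivalence
cannot always be extended over the ball. Consequently the diffeomorphism type
of an $8$--dimensional Blaschke manifold cannot be deduced merely from the fact
that the fibres at one point are great circles. No Blaschke metric on
$\CP^{4}\#\Sigma^{8}$ is claimed.

The proof plays two known results against each other. Kramer and Stolz [13]
showed that connected sum with $\Sigma^{8}$ does not change the diffeomorphism
type of $\HP^{2}$, whereas Kawakubo [11] showed that it does change that of
$\CP^{4}$. The first fact produces an exotic diffeomorphism which takes Hopf
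circles to great circles. The second prevents the resulting fibration from
being deformed back. Descriptions of $\Sigma^{8}$ by means of twisted bundles
go back to Frank [3], and explicit models were given by Speran\c{c}a [17];
these are not used below. What is new here, as far as we know, is the
connection with great circle fibrations.

Section two constructs the flows $X_{\phi}$ and their straightening maps.
Section three shows that $C(X)$ is unchanged by deformation, and section four
proves the two theorems. The last section writes down an example with rational
coefficients, and explains why first--order homotopy data do not detect it. Our
counterexample is seven--dimensional. We do not decide whether a retraction
exists for $\Sp^{5}$, or for any particular sphere of dimension above seven.

\section{Local model of a great circle flow}

Let $X$ be a great circle flow on the unit sphere of $V$. Its orbit through
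$v$ is the unit--speed great circle with initial velocity $X(v)$. The flow
$\Phi_{t}$ of $X$ therefore satisfies
\begin{equation}
\Phi_{t}(v)=\cos t\ v+\sin t\ X(v)\ ,\qquad
X(\Phi_{t}(v))=-\sin t\ v+\cos t\ X(v)\ .
\end{equation}
In particular $\Phi$ is a smooth free action of $\Sp^{1}=\R/2\pi\Z$. Let
$\mathcal{J}(V)$ be the manifold of orthogonal complex structures on $V$. The
invariance condition, similar to one in [9], will be used in the following form.

\begin{lemma}
Let $J:\Sp^{2n+1}\to\mathcal{J}(V)$ be a smooth map such that
\[J(e^{tJ(v)}v)=J(v)\]
for all $v$ and $t$. Then $X(v)=J(v)v$ is a great circle flow.
\end{lemma}

\begin{proof}
The vector $J(v)v$ has length one and is orthogonal to $v$. The curve
$c(t)=e^{tJ(v)}v=\cos t\ v+\sin t\ J(v)v$ is a great circle, and
$c'(t)=J(v)c(t)=J(c(t))c(t)$. Hence it is the orbit of $X$ through $v$.
\end{proof}

Now take $V=\Hq^{2}$, with scalars acting on the left. The fibres of
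$\pi:\Sp^{7}\to\Sp^{4}$ are the great $3$--spheres $\Hq v\cap\Sp^{7}$. Given a
smooth map $\phi:\Sp^{4}\to\Sp^{2}\subset\operatorname{Im}\Hq$, let $J(v)$ be
left multiplication by $\phi(\pi(v))$. Since $e^{tJ(v)}v$ lies in $\Hq v$, the
hypothesis of lemma 1 holds, and
\[X_{\phi}(v)=\phi(\pi(v))\,v\]
is a great circle flow. Constant maps $\phi$ give Hopf flows. We write
$X_{0}(v)=iv$ for the one belonging to $\phi\equiv i$.

If $\phi=\phi_{1}i+\phi_{2}j+\phi_{3}k$, then $X_{\phi}$ is the combination of
the three Killing fields $iv$, $jv$, $kv$ with coefficients
$\phi_{a}\circ\pi$. These fields are divergence--free, and they annihilate the
coefficients, because they are tangent to the fibres of $\pi$. Thus $X_{\phi}$
preserves volume.

Homotopic smooth maps are smoothly homotopic. Hence
\begin{equation}
\phi\simeq\phi'\ \ \Rightarrow\ \ X_{\phi}\ \hbox{and}\ X_{\phi'}\
\hbox{are joined by a path in}\ \mathcal{F}(\Sp^{7})\ .
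\end{equation}

We next describe the changes of coordinates which make $J$ constant. Let
\[\xi=\{(\ell,v)\in\HP^{1}\times V\ |\ v\in\ell\}\]
be the tautological bundle. We regard it as an oriented Euclidean vector bundle
of real rank four over $\Sp^{4}$. Its unit sphere bundle is identified with
$\Sp^{7}$ by $(\ell,v)\mapsto v$.

\begin{definition}
A ``fibrewise rotation'' is a diffeomorphism of $\Sp^{7}$ induced by a smooth
automorphism of $\xi$ which covers the identity of $\Sp^{4}$, and which is an
orientation--preserving linear isometry on each fibre.
\end{definition}

\begin{lemma}
The flows $X_{\phi}$ are exactly the images $\gamma_{*}X_{0}$ of the Hopf flow
under fibrewise rotations $\gamma$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a fibrewise rotation, and fix a line $\ell=\Hq v$, with
$|v|=1$. Every element of $SO(\Hq)$ has the form $p\mapsto apb$ for unit
quaternions $a,b$. So on $\ell$ we have $\gamma(pv)=apb\,v$, and
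\[\gamma(i\,pv)=(ai\bar{a})\,\gamma(pv)\ .\]
Since $\gamma$ is linear on $\ell$, the field $X=\gamma_{*}X_{0}$ is given
there by left multiplication by $\phi(\ell):=ai\bar{a}\in\Sp^{2}$. The
components of $\phi\circ\pi$ are the inner products of $X(v)$ with $iv$, $jv$
and $kv$. Hence $\phi$ is smooth, and $X=X_{\phi}$.

Conversely, let $\phi$ be given. The map $\Sp^{3}\to\Sp^{2}$,
$a\mapsto ai\bar{a}$, is a principal circle bundle. Its pullback by $\phi$ is
trivial, because $H^{2}(\Sp^{4};\Z)=0$. Therefore $\phi=qi\bar{q}$ for some
smooth map $q:\Sp^{4}\to\Sp^{3}$. The map
\begin{equation}
\gamma_{q}(v)=q(\pi(v))\,v
\end{equation}
is a fibrewise rotation, and the preceding calculation gives
$(\gamma_{q})_{*}X_{0}=X_{\phi}$.
\end{proof}

Each $X_{\phi}$ is thus a Hopf flow in suitable coordinates. The question is
whether these coordinates can be reached by a deformation, and the next
section provides an invariant for deciding it.

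\section{The closed manifold of a great circle flow}

From now on $V=\R^{8}$, and $D^{8}$ is its unit ball. If $W$ is a compact
manifold with boundary $\Sp^{7}$, and $h$ is a diffeomorphism of $\Sp^{7}$, we
write $D^{8}\cup_{h}W$ for the smooth manifold obtained by identifying
$v\in\partial D^{8}$ with $h(v)\in\partial W$. It is oriented so as to agree
with the standard orientation of $D^{8}$. For $h$ orientation--preserving, let
$\Sigma_{h}$ be the homotopy sphere obtained in this way from two balls.

We use the following standard facts (cf. [12]).
\begin{itemize}
\item The group $\Theta_{8}$ of homotopy $8$--spheres is $\Z/2$, with generator
$\Sigma^{8}$. Its subgroup $bP_{9}$ of boundaries of parallelisable manifolds
is zero.
\item The assignment $h\mapsto\Sigma_{h}$ is a homomorphism onto $\Theta_{8}$.
Its kernel consists of those $h$ which extend to diffeomorphisms of $D^{8}$.
\item $D^{8}\cup_{h}W$ is diffeomorphic to the connected sum of
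$D^{8}\cup_{\rm id}W$ with $\Sigma_{h}$.
\end{itemize}
Since $\Theta_{8}$ has order two, the orientation of a summand $\Sigma_{h}$
never matters.

For a great circle flow $X$, let $D(X)$ be the quotient of
$\Sp^{7}\times\{z\in\C\ |\ |z|\leq1\}$ by the relation
$(\Phi_{t}(v),z)\sim(v,e^{it}z)$. This is the disc bundle associated with the
fibration. Its boundary is identified with $\Sp^{7}$ by $v\mapsto[v,1]$.

\begin{definition}
The ``closed manifold of $X$'' is the oriented manifold
\[C(X):=D^{8}\cup_{\rm id}D(X)\ .\]
\end{definition}

Suppose that $X$ is a Hopf flow, and identify $V$ with $\C^{4}$ by means of its
complex structure. The maps $v\mapsto[v:1]$ on $D^{8}$, and
$[v,z]\mapsto[v:\bar{z}]$ on $D(X)$, are embeddings in $\CP^{4}$ with
complementary images, and they agree on the common boundary. Hence $C(X)$ is
diffeomorphic to $\CP^{4}$.

\begin{lemma}
Let $X,X'$ be great circle flows, and let $h$ be a diffeomorphism of $\Sp^{7}$
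with $h_{*}X'=X$.

$(i)$ If $h$ preserves orientation, then $C(X')\cong C(X)\#\Sigma_{h}$.

$(ii)$ If $h$ extends to a diffeomorphism of $D^{8}$, then there is a
diffeomorphism $C(X')\to C(X)$, which preserves or reverses orientation
according as $h$ does.
\end{lemma}

\begin{proof}
The formula $[v,z]\mapsto[h(v),z]$ defines a diffeomorphism $D(X')\to D(X)$
which equals $h$ on the boundary. Combined with the identity of $D^{8}$, it
identifies $C(X')$ with $D^{8}\cup_{h}D(X)$, which gives $(i)$. Combined
instead with an extension of $h$ to $D^{8}$, it gives $(ii)$.
\end{proof}

Compact group actions are rigid under small perturbations. In the present
situation this can be seen directly from (1).

\begin{lemma}
The oriented diffeomorphism type of $C(X)$ is a locally constant function on
$\mathcal{F}(\Sp^{7})$ in the $C^{1}$ topology, and hence in each $C^{r}$
topology with $r\geq1$.
\end{lemma}

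\begin{proof}
Let the circle act isometrically on $V\oplus V$ by
\[R_{t}(a,b)=(\cos t\ a+\sin t\ b\ ,\ -\sin t\ a+\cos t\ b)\ .\]
For a great circle flow $X$, put $\iota_{X}(v)=(v,X(v))$. This is an embedding
of $\Sp^{7}$, and (1) says that
$\iota_{X}\circ\Phi_{t}=R_{t}\circ\iota_{X}$. Its image $Y$ is therefore a
compact $R_{t}$--invariant submanifold. For small $\varepsilon$, the
nearest--point retraction $\rho$ of the $\varepsilon$--neighbourhood of $Y$
onto $Y$ is smooth and commutes with $R_{t}$.

If $X'$ is a great circle flow sufficiently close to $X$, with flow
$\Phi'_{t}$, we may define
\[h=\iota_{X}^{-1}\circ\rho\circ\iota_{X'}:\Sp^{7}\to\Sp^{7}\ .\]
This map is smooth, and satisfies $h\circ\Phi'_{t}=\Phi_{t}\circ h$. As $X'$
tends to $X$ in $C^{1}$, it tends to the identity in $C^{1}$. The same is
true, uniformly for $s\in[0,1]$, of the maps
\[h_{s}(v)=\frac{(1-s)v+sh(v)}{|(1-s)v+sh(v)|}\ .\]
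Diffeomorphisms form a $C^{1}$--open set, so for $X'$ close to $X$ the $h_{s}$
are an isotopy from the identity to $h$. Thus $h$ extends to an
orientation--preserving diffeomorphism of $D^{8}$, and lemma 3$(ii)$ applies.
\end{proof}

We also need to know that the invariant can detect the exotic sphere. This is
due to Kawakubo [11]. We include a short proof, using the normal invariants of
surgery theory (cf. [18]).

\begin{lemma}
$\CP^{4}\#\Sigma^{8}$ is not diffeomorphic to $\CP^{4}$.
\end{lemma}

\begin{proof}
Let $f:\CP^{4}\#\Sigma^{8}\to\CP^{4}$ be the standard homeomorphism, and let
$c:\CP^{4}\to\Sp^{8}$ collapse the complement of a ball. The normal invariant
of $f$ is $c^{*}\nu\in[\CP^{4},G/O]$, where $\nu\in\pi_{8}(G/O)$ is the normal
invariant of $\Sigma^{8}$. The kernel of $\Theta_{8}\to\pi_{8}(G/O)$ is
$bP_{9}=0$, so $\nu\neq0$.

The cofibration $\CP^{3}\to\CP^{4}\to\Sp^{8}$ gives an exact sequence
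\[[S\CP^{3},G/O]\longrightarrow\pi_{8}(G/O)
\stackrel{c^{*}}{\longrightarrow}[\CP^{4},G/O]\ ,\]
where $S$ denotes reduced suspension. Apart from the base point, $S\CP^{3}$
has cells only in dimensions $m=3,5,7$. In these dimensions $\pi_{m}(G/O)=0$,
because the stable $J$--homomorphism is onto in degree $m$ and
$\pi_{m-1}(O)=0$. The first term of the sequence therefore vanishes, so
$c^{*}\nu\neq0$. It follows that $f$ is not homotopic to a diffeomorphism.

On the other hand, suppose that $F:\CP^{4}\to\CP^{4}\#\Sigma^{8}$ is a
diffeomorphism. By cellular approximation, self--maps of $\CP^{4}$ are
classified up to homotopy by their effect on $H^{2}(\CP^{4};\Z)$. The homotopy
equivalence $f\circ F$ is thus homotopic either to the identity or to complex
conjugation. In both cases $f$ is homotopic to a diffeomorphism, which is a
contradiction.
\end{proof}

\section{Circle fibrations of $\Sp^{7}$ and the exotic $8$--sphere}

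In view of lemmas 2--5, we are looking for a fibrewise rotation which does not
extend over the ball. We obtain one from the quaternionic projective plane,
with the help of two published theorems.

\vspace{.1in}

{\bf (KS)} (Kramer and Stolz [13], Theorem A.) {\em Let $M$ be a closed, simply
connected smooth manifold of dimension other than four, whose total integral
homology is $\Z\oplus\Z\oplus\Z$. Then $M\#\Sigma$ is diffeomorphic to $M$ for
every homotopy sphere $\Sigma$ of the same dimension.}

\vspace{.1in}

{\bf (H)} (Haefliger [8].) {\em Two homotopic smooth embeddings of a closed
connected $p$--manifold in an $m$--manifold are smoothly isotopic, provided that
$2m>3(p+1)$ and that the embeddings are $(2p-m+2)$--connected maps.}

\vspace{.1in}

We apply the first to $M=\HP^{2}$. The second is needed for $p=4$ and $m=8$,
where it applies to any two homotopic embeddings of $\Sp^{4}$ in a
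$3$--connected $8$--manifold.

Regard $\HP^{2}$ as the space of left quaternionic lines $[v:t]$ in
$\Hq^{2}\oplus\Hq$. The map
\[[v:t]\mapsto(\Hq v\ ,\ \bar{t}v/|v|^{2})\]
identifies the complement of $[0:1]$ with the total space of $\xi$. It takes
the region $|t|\leq|v|$ onto the unit disc bundle $D(\xi)$, and it takes
$[v:1]$ to $(\Hq v,v)$ when $|v|=1$. Hence
\[\HP^{2}=D^{8}\cup_{\rm id}D(\xi)\ .\]
The Euler class and the first Pontryagin class of $\xi$ take the values $\pm1$
and $\pm2$ respectively on $\Sp^{4}$. Only their non--vanishing will matter.

\begin{proposition}
There is a fibrewise rotation $\gamma$ of $\Sp^{7}$ with
$\Sigma_{\gamma}=\Sigma^{8}$.
\end{proposition}

\begin{proof}
Choose an orientation--preserving diffeomorphism $h$ of $\Sp^{7}$ with
$\Sigma_{h}=\Sigma^{8}$, and put
\[M_{h}=D^{8}\cup_{h}D(\xi)\cong\HP^{2}\#\Sigma^{8}\ .\]
By (KS) there is a diffeomorphism $F:M_{h}\to\HP^{2}$. We will change $F$ by
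isotopies until it is linear on $D(\xi)$.

Let $\zeta:\Sp^{4}\to D(\xi)$ be the zero section, viewed in either manifold.
Both manifolds are obtained from $D(\xi)$ by attaching an $8$--cell. So they
are $3$--connected, and $\zeta$ generates $\pi_{4}\cong H_{4}\cong\Z$ in each.
Therefore $[F\circ\zeta]=\pm[\zeta]$ in $\pi_{4}(\HP^{2})$. In each manifold
the tangent bundle restricts along $\zeta$ to $T\Sp^{4}\oplus\xi$. The first
Pontryagin classes of the two manifolds thus take the same non--zero value on
$[\zeta]$. Since $F$ preserves these classes, the sign is positive.

By (H), the embeddings $F\circ\zeta$ and $\zeta$ are isotopic. Using the
isotopy extension theorem, we may suppose that $F\circ\zeta=\zeta$. Now
$F|_{D(\xi)}$ and the inclusion of $D(\xi)$ are two closed tubular
neighbourhoods of the same submanifold of $\HP^{2}$. We invoke the uniqueness
theorem for such neighbourhoods, together with isotopy extension (cf. [10],
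chapters 4 and 8). After a further ambient isotopy, $F$ maps $D(\xi)$ onto
$D(\xi)$ by an orthogonal bundle automorphism covering the identity of
$\Sp^{4}$. This automorphism preserves the orientation of the fibres, since
otherwise the Euler class of $\xi$ would equal its own negative. Its
restriction $\gamma$ to $\Sp^{7}$ is therefore a fibrewise rotation.

Finally, $F$ must map the complementary ball $D^{8}\subset M_{h}$
diffeomorphically onto the complementary ball $D^{8}\subset\HP^{2}$. A point
$v$ on the boundary of the first ball is identified with
$h(v)\in\partial D(\xi)$, and so is sent to $\gamma(h(v))$. Thus
$\gamma\circ h$ extends to a diffeomorphism of $D^{8}$. It follows that
$\Sigma_{\gamma}+\Sigma_{h}=0$ in $\Theta_{8}$, that is,
$\Sigma_{\gamma}=\Sigma^{8}$.
\end{proof}

Fix $\gamma$ as in the proposition. By lemma 2 we have
$\gamma_{*}X_{0}=X_{\psi}$ for some smooth map $\psi:\Sp^{4}\to\Sp^{2}$.
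Applying lemma 3$(i)$ to $h=\gamma^{-1}$ gives
\[C(X_{\psi})\cong C(X_{0})\#\Sigma_{\gamma^{-1}}
\cong\CP^{4}\#\Sigma^{8}\ .\]
By lemma 5, this manifold is not diffeomorphic to $\CP^{4}$. By lemma 4, no
path in $\mathcal{F}(\Sp^{7})$ joins $X_{\psi}$ to a Hopf flow. In view of (2),
the map $\psi$ must be essential.

The set of homotopy classes of maps $\Sp^{4}\to\Sp^{2}$ is
$\pi_{4}(\Sp^{2})=\Z/2$. So every essential $\phi$ is homotopic to $\psi$, and
every other $\phi$ is homotopic to the constant $i$. From (2) and lemma 4 we
obtain
\begin{equation}
C(X_{\phi})\cong
\begin{cases}
\CP^{4} & \hbox{if $\phi$ is null--homotopic,}\\
\CP^{4}\#\Sigma^{8} & \hbox{if $\phi$ is essential.}
\end{cases}
\end{equation}

To count components, let $\sigma\in O(8)$ be a reflection. If $X$ is a great
circle flow, so is $\sigma_{*}X$, and by lemma 3$(ii)$ its closed manifold is
$C(X)$ with the opposite orientation. Both manifolds in (4) have signature
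$\pm1$, so neither admits an orientation--reversing diffeomorphism. The closed
manifolds of
\[X_{0}\ ,\quad\sigma_{*}X_{0}\ ,\quad X_{\psi}\ ,\quad\sigma_{*}X_{\psi}\]
are therefore pairwise distinct as oriented smooth manifolds. By lemma 4 these
four flows lie in different components. A deformation retraction onto
$\mathcal{H}(\Sp^{7})$ would supply a path from $X_{\psi}$ to a Hopf flow, and
so cannot exist. This proves the first of our results.

\begin{theorem}
For every smooth map $\phi:\Sp^{4}\to\Sp^{2}$, the vector field
$X_{\phi}(v)=\phi(\pi(v))\,v$ is a volume--preserving great circle flow on
$\Sp^{7}$. It can be joined to a Hopf flow by a path in $\mathcal{F}(\Sp^{7})$
if and only if $\phi$ is null--homotopic. The space $\mathcal{F}(\Sp^{7})$ has
at least four components, and does not deformation retract onto
$\mathcal{H}(\Sp^{7})$.
\end{theorem}

Lemma 2 provides, for every $\phi$, a diffeomorphism carrying $X_{\phi}$ to
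$X_{0}$. Suppose that some diffeomorphism carrying $X_{\phi}$ to a Hopf flow
extends over the ball. Then $C(X_{\phi})\cong\CP^{4}$ by lemma 3$(ii)$. Together
with (4) and lemma 5, this gives the second result.

\begin{theorem}
If $\phi$ is essential, then $C(X_{\phi})$ is diffeomorphic to
$\CP^{4}\#\Sigma^{8}$, and not to $\CP^{4}$. There are diffeomorphisms of
$\Sp^{7}$ carrying $X_{\phi}$ to a Hopf flow, but none of them extends to a
diffeomorphism of the ball.
\end{theorem}

The definition of $C(X)$ makes sense for any smooth free circle action on
$\Sp^{7}$. Along a smooth one--parameter family of such actions the closed
manifolds form a fibre bundle over the interval, by Ehresmann's theorem. Hence
an essential $X_{\phi}$ cannot be deformed to a Hopf flow through smooth free
actions, even if the orbits are allowed to stop being great circles along the
way.

\section{The classical models and an explicit example}

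It is instructive to try the construction of section two in lower dimensions.
For $V=\Hq$ there is only one quaternionic line. The function $\phi$ is then
constant, and we recover one of the two families of Hopf flows on $\Sp^{3}$.
For $V=\Hq\oplus\C$, lemma 1 applies to
\[X(v_{1},v_{2})=(\phi(|v_{2}|^{2})\,v_{1}\ ,\ iv_{2})\ ,\]
where $\phi:[0,1]\to\Sp^{2}$ is any smooth path. This gives many great circle
flows on $\Sp^{5}$ which are not Hopf flows. All of them can be deformed to
Hopf flows, because the interval is contractible. On $\Sp^{7}$ the interval is
replaced by $\Sp^{4}$, which carries an essential map to $\Sp^{2}$.

Although proposition 1 is not constructive, Theorem 1 applies to every
essential map, so an example is easily written down. Identify $\HP^{1}$ with
the unit sphere in $\Hq\oplus\R$, so that
\[\pi(v_{1},v_{2})=(u,s)=(2\bar{v}_{1}v_{2}\ ,\ |v_{1}|^{2}-|v_{2}|^{2})\ .\]
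The quaternion $w=ui\bar{u}$ is imaginary and has norm $|u|^{2}$. Put
\[q(u,s)=\frac{s+w}{\sqrt{s^{2}+|u|^{4}}}\in\Sp^{3}\ .\]
For $0\leq\tau\leq1$ the expression $s+|u|^{-\tau}w$, interpreted as $s$ when
$u=0$, is continuous and nowhere zero on $\Sp^{4}$. After normalisation it is a
homotopy from $q$ to the suspension of the Hopf map $\Sp^{3}\to\Sp^{2}$. Thus
$q$ generates $\pi_{4}(\Sp^{3})=\Z/2$. The Hopf map induces an isomorphism
$\pi_{4}(\Sp^{3})\to\pi_{4}(\Sp^{2})$, so $\phi=qi\bar{q}$ is essential. We
conclude that
\[X(v)=\frac{(s+w)\,i\,(s-w)}{s^{2}+|u|^{4}}\ v\]
is a great circle flow on $\Sp^{7}$ which cannot be deformed to a Hopf flow.
Its components are rational functions without poles on the sphere. By Theorem
2, the straightening map $\gamma_{q}$ of (3) is an exotic diffeomorphism.

One may equally choose an essential $\phi$ which is equal to $i$ outside an
arbitrarily small disc in $\Sp^{4}$. The flow $X_{\phi}$ then agrees with the
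Hopf flow outside an arbitrarily thin neighbourhood of a single great
$3$--sphere, and still cannot be deformed to it.

Let us finally compare these examples with the infinitesimal theory of [2], in
which the tangent data of a great circle fibration are described by linear maps
without real eigenvalues. Extend $J(v)=\phi(\pi(v))$ and $X_{\phi}$ to
$V\setminus\{0\}$, homogeneously of degrees zero and one. Then
\[(dX_{\phi})_{v}=J(v)+N_{v}\ ,\qquad N_{v}(y)=(dJ_{v}(y))\,v\ .\]
The map $N_{v}$ vanishes on $\Hq v$ and takes its values in $\Hq v$, a subspace
which $J(v)$ preserves. So for every $t$ the map $J(v)+tN_{v}$ is block
triangular, with the same diagonal blocks as $J(v)$, and its eigenvalues are
$\pm\sqrt{-1}$.

Moreover $\pi_{4}(SO(8)/U(4))=0$, since $\pi_{4}(SO(8))=0$ and
$\pi_{3}(U(4))\to\pi_{3}(SO(8))$ is injective. Hence $\phi$, viewed as a map
$\Sp^{4}\to\mathcal{J}(V)$, is joined to a constant by a homotopy $J_{t}$. The
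derivative of $X_{\phi}$ can therefore be deformed to that of a Hopf flow
through fields of linear maps without real eigenvalues. Likewise the fields
$J_{t}(\pi(v))\,v$ deform $X_{\phi}$ to a Hopf flow through unit vector fields.
What must fail during this homotopy is the invariance required in lemma 1.

Two further questions are left open by our method. The first is whether a
retraction exists for continuous great circle fibrations with the $C^{0}$
topology, where the argument of lemma 4 is not available. The second concerns
contact structures. The plane field orthogonal to a great circle flow on
$\Sp^{3}$ is always a contact structure [4], but this fails in higher
dimensions [7]. We do not know whether the new components of
$\mathcal{F}(\Sp^{7})$ contain a flow whose orthogonal hyperplane field is
contact.

\section{References}

\noindent
[1] Besse, A. {\em Manifolds all of whose Geodesics are Closed}, Springer 1978

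\noindent
[2] Cahn, P., Gluck, H. and Nuchi, H. {\em Deformation and extension of
fibrations of spheres by great circles}, arXiv preprint, 2015; see also {\em
Germs of fibrations of spheres by great circles always extend to the whole
sphere}, Algebr. Geom. Topol. 18 (2018)

\noindent
[3] Frank, D. {\em An invariant for almost--closed manifolds}, Bull. Amer.
Math. Soc. 74 (1968) 562--567

\noindent
[4] Gluck, H. {\em Great circle fibrations and contact structures on the
3--sphere}, arXiv preprint, 2018

\noindent
[5] Gluck, H. and Warner, F. {\em Great circle fibrations of the
three--sphere}, Duke Math. J. 50 (1983) 107--132

\noindent
[6] Gluck, H., Warner, F. and Yang, C.~T. {\em Division algebras, fibrations of
spheres by great spheres and the topological determination of space by the
gross behavior of its geodesics}, Duke Math. J. 50 (1983) 1041--1076

\noindent
[7] Gluck, H. and Yang, J. {\em Great circle fibrations and contact structures
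on odd--dimensional spheres}, arXiv preprint, 2019

\noindent
[8] Haefliger, A. {\em Plongements diff\'{e}rentiables de vari\'{e}t\'{e}s dans
vari\'{e}t\'{e}s}, Comment. Math. Helv. 36 (1961) 47--82

\noindent
[9] Harris, A. and Wysocki, K. {\em Branch structure of $J$--holomorphic curves
near periodic orbits of a contact manifold}, arXiv preprint, 2007

\noindent
[10] Hirsch, M. {\em Differential Topology}, Springer 1976

\noindent
[11] Kawakubo, K. {\em Inertia groups of low dimensional complex projective
spaces and some free differentiable actions on spheres, I}, Proc. Japan Acad.
44 (1968) 873--875

\noindent
[12] Kervaire, M. and Milnor, J. {\em Groups of homotopy spheres: I}, Ann. of
Math. 77 (1963) 504--537

\noindent
[13] Kramer, L. and Stolz, S. {\em A diffeomorphism classification of manifolds
which are like projective planes}, J. Differential Geom. 77 (2007) 177--188

\noindent
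[14] McKay, B. {\em Dual curves and pseudoholomorphic curves}, Selecta Math. 9
(2003) 251--311

\noindent
[15] McKay, B. {\em The Blaschke conjecture and great circle fibrations of
spheres}, Amer. J. Math. 126 (2004) 1155--1191

\noindent
[16] Sato, H. {\em On topological Blaschke conjecture I}, in ``Geometry of
Geodesics and Related Topics'', Adv. Stud. Pure Math. 3 (1984) 231--238

\noindent
[17] Speran\c{c}a, L. {\em Pulling back the Gromoll--Meyer construction and
models of exotic spheres}, Proc. Amer. Math. Soc. 144 (2016) 3181--3196

\noindent
[18] Wall, C.~T.~C. {\em Surgery on Compact Manifolds}, second edition, Amer.
Math. Soc. 1999

\noindent
[19] Yang, C.~T. {\em Smooth great circle fibrations and an application to the
topological Blaschke conjecture}, Trans. Amer. Math. Soc. 320 (1990) 507--524

\end{document}
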